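\documentclass[11pt]{article}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks,citecolor=blue,linkcolor=black]{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\ii}{\mathrm i}
\newcommand{\eps}{\varepsilon}
\newcommand{\hH}{\widehat H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cI}{\mathcal I}
\newcommand{\cV}{\mathcal V}
\newcommand{\cB}{\mathcal B}
\newcommand{\cK}{\mathcal K}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spec}{spec}

\title{\textbf{Almost conservation of the actions down to $L^2$\\
for the nonlinear quantum harmonic oscillator}}
\author{Claude}
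\date{Autonomous unpublished manuscript}

\begin{document}
\setcounter{tocdepth}{1}
\maketitle

\begin{abstract}
We study solutions of size $\eps\ll1$ of the nonlinear quantum harmonic oscillator on $\R^d$ with a multiplicative potential $V$. For almost every $V$, of any size, the low actions are almost preserved for times $\eps^{-r}$, with $r$ arbitrary. This holds for all odd powers up to the energy-critical one. Up to the mass-critical power, the data need only belong to $L^2$. In dimension one we reach times $\eps^{-c\log\log(1/\eps)}$ for random potentials, and $\exp(\eps^{-a})$ for some explicit ones.
\end{abstract}

\tableofcontents

\section{Introduction}

Near an elliptic equilibrium, a Hamiltonian partial differential equation is a weakly coupled system of infinitely many oscillators. A basic question is how long each oscillator keeps its amplitude. Birkhoff normal forms answer it when the frequencies are non-resonant and the solution is very smooth. Much less is known for solutions that are as rough as the Cauchy theory allows.

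For the nonlinear quantum harmonic oscillator on the line, Abou Khalil \cite{AK} proved that the first $N$ actions of a solution which is small in the energy space are almost preserved for times $\eps^{-r}$. Her non-resonance assumption is verified for random potentials whose size is small in terms of $N$ and $r$. We remove the restriction on the potential, enlarge the class of data (to $L^2$ for the cubic and quintic equations), reach super-polynomial times, and treat higher dimensions. The proof makes no change of variables. It builds an almost conserved quantity by filtering the solution in time.

\subsection{The model}

Let $d,p\ge1$ be integers, $T=-\Delta+|x|^2$ and $\hH^\sigma=\{f\in H^\sigma(\R^d):\langle x\rangle^\sigma f\in L^2\}$. We consider
\begin{equation}\label{NLS}\tag{NLS}
\ii\partial_tu=Lu\pm|u|^{2p}u,\qquad L=T+V,\qquad u(0)=u^{(0)}\neq0,
\end{equation}
where $V$ belongs to $\cV:=\hH^{\sigma_d}(\R^d;\R)$, $\sigma_d=\lfloor d/2\rfloor+1$. We assume that the critical exponent
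\[
s:=\max\Big(0,\frac d2-\frac1p\Big)\quad\text{satisfies}\quad s\le1 .
\]
This allows every $p$ when $d\le2$, and $(d,p)=(3,1),(3,2),(4,1)$. We have $s=0$ for $(d,p)=(1,1),(1,2),(2,1)$. The size of the datum is
\begin{equation}\label{size}
\eps:=\begin{cases}\|u^{(0)}\|_{L^2}&\text{if }s=0,\text{ with }u^{(0)}\in L^2,\\[2pt]
\|u^{(0)}\|_{L^2}^{1-s}\,\|u^{(0)}\|_{\hH^1}^{s}&\text{if }s>0,\text{ with }u^{(0)}\in\hH^1.\end{cases}
\end{equation}
For small $\eps$ there is a unique global solution in the usual Strichartz class (Proposition \ref{gwp}).

The operator $L$ is self-adjoint on $\hH^2$ and has compact resolvent. Let $\Lambda_1\le\Lambda_2\le\cdots$ be its eigenvalues and $(\psi_j)_{j\ge1}$ an associated real orthonormal basis. For a finitely supported sequence of integers $k=(k_i)_{i\ge1}$, put $|k|=\sum|k_i|$ and $\Omega_k=\Omega_k(V)=\sum k_i\Lambda_i$.

\begin{defi}[Smallest divisor of a mode]\label{defbeta}
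For $j\ge1$ and $n\ge2$,
\[
\beta_j(n):=\inf\Big\{\dist(\Omega_k,2\Z):\ |k|\le n,\ \sum_ik_i=0,\ k_j\ne0\Big\}\in[0,1].
\]
\end{defi}

If $d=1$ and the spectrum is strongly $N,n+2$ non-resonant in the sense of \cite[Definition 1.1]{AK}, then $\beta_j(n)>0$ for $j\le N$. Indeed, for $y\in\Z$, the number $\Omega_k-2y$ is the limit of $\Omega_k+\Lambda_i-\Lambda_{i+y}$ as $i\to\infty$, by Lemma \ref{accum}.

\subsection{Main results and comments}

The actions are $I_j(u)=|\langle u,\psi_j\rangle|^2$. The first theorem is deterministic, and its constants are uniform in $j$ and $r$.

\begin{thm}\label{main}
Let $V\in\cV$. There are $c,C>0$, depending only on $(d,p,V)$, with the following property. If $j\ge1$, $r\ge2$ are integers and
\begin{equation}\label{small}
\eps\le c\,\big(r^{-2p-3}\,\beta_j(4pr+2)\big)^{p+2},
\end{equation}
then the solution of \eqref{NLS} satisfies
\[
|t|\le\eps^{-r}\quad\Longrightarrow\quad
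|I_j(u(t))-I_j(u^{(0)})|\le\frac{C}{\beta_j(4p+2)^2}\,\eps^{2p}\,\|u^{(0)}\|_{L^2}^2 .
\]
\end{thm}

Let $(h_n)_{n\ge1}$ be the Hermite functions and $\varphi_n(x)=2^{d/4}\prod_lh_{n_l}(\sqrt2x_l)$ for $n\in(\N^*)^d$. We draw
\begin{equation}\label{random}
V=\sum_ng_nP_n\varphi_n,\qquad P_n>0,\qquad\sum_n|n|^{\sigma_d}P_n^2<\infty,
\end{equation}
with independent standard Gaussian variables $g_n$. Almost surely the series converges in $\cV$. The random potentials of \cite{AK} are of this form.

\begin{thm}\label{nonres}
\begin{enumerate}
\item[(i)] Let $V$ be given by \eqref{random}. Almost surely, $\beta_j(n)>0$ for all $j$ and $n$.
\item[(ii)] Suppose also that $d=1$ and $P_n\ge(2n)^{-A_0}$ for some $A_0$ and all $n$. Almost surely, there is $A>1$ such that $\beta_j(n)\ge(2j)^{-A^n}$ for all $j$ and $n$.
\item[(iii)] Let $d=1$ and $N\ge1$. For Lebesgue almost all $E_1<\dots<E_N<2N+1$, there are a smooth $V\in\cV$ and $\gamma>0$ such that $\Lambda_j=E_j$ and $\beta_j(n)\ge\gamma n^{-N-1}$ for all $j\le N$ and all $n$.
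\end{enumerate}
\end{thm}

\begin{cor}\label{times}
Write $\Delta_j(t)=|I_j(u(t))-I_j(u^{(0)})|\,/\,\|u^{(0)}\|_{L^2}^2$. In the three cases of Theorem \ref{nonres}, respectively, the following holds.
\begin{enumerate}
\item[(i)] Almost surely, for all $N$ and $r$ there are $\eps_0,C>0$ such that, if $\eps\le\eps_0$,
\[
j\le N,\quad|t|\le\eps^{-r}\quad\Longrightarrow\quad\Delta_j(t)\le C\eps^{2p}.
\]
\item[(ii)] Almost surely, there are $\eps_0,\mu,\alpha>0$ such that, if $\eps\le\eps_0$, then for every $j\ge1$,
\[
|t|\le\eps^{-\mu\log\frac{\log(1/\eps)}{\log(2j)}}\quad\Longrightarrow\quad\Delta_j(t)\le(2j)^\alpha\eps^{2p}.
\]
\item[(iii)] Let $a=\frac1{(p+2)(N+2p+4)}$. There are $\eps_0,C>0$ such that, if $\eps\le\eps_0$,
\[
j\le N,\quad|t|\le\exp(\eps^{-a})\quad\Longrightarrow\quad\Delta_j(t)\le C\eps^{2p}.
\]
\end{enumerate}
\end{cor}

\noindent\textbf{Comments regarding the main results.}
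Theorem 1.2 of \cite{AK} concerns $d=1$ and small $\eps_1=\|u^{(0)}\|_{\hH^1}$. It bounds the variation of the first $N$ actions by $C\eps_1^{2p+2-\nu}$, $\nu>0$, for $|t|<\eps_1^{-2r}$. Its hypothesis is shown to hold almost surely on the event $\|V\|_{\hH^1}\lesssim_rN^{-1/6}$.

\noindent-- \emph{Data and error.} We have $\eps\le\eps_1$, so our error is $O(\eps_1^{2p+2})$, with no loss $\nu$. When $s=0$ the solution may have infinite energy. When $0<s<1$ the energy may be as large as we like, provided the mass is small enough. The mass-critical and energy-critical equations are included.

\noindent-- \emph{Potential.} No smallness is required, and a single event of probability one works for all $N$ and $r$.

\noindent-- \emph{Time and number of modes.} By Corollary \ref{times}(ii), each fixed action is controlled up to time $\eps^{-c\log\log(1/\eps)}$. Up to time $\eps^{-r}$, the estimate is non-trivial for $\eps^{-c_r}$ modes, with $c_r>0$.

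\noindent-- \emph{Dimension.} The case $d\ge2$ with a multiplicative potential was left open in \cite{AK}. Corollary \ref{times}(i) covers, for instance, the Gross--Pitaevskii equation in $L^2(\R^2)$ and in $\hH^1(\R^3)$.

\noindent-- \emph{Limitations.} For $d\ge2$ the non-resonance result is qualitative, so the times are only polynomial. For $s>0$ we do not go below $\hH^1$. For a given time scale, \eqref{small} uses divisors of higher order than \cite{AK} does. This costs nothing for random potentials, since Theorem \ref{nonres} gives all orders at once.

\medskip
\noindent\textbf{Literature and related results.}
Normal forms for smooth solutions are developed in \cite{BG06} and, for the harmonic oscillator on $\R^d$ with a Hermite multiplier in place of $V$, in \cite{GIP}. There the regularity has to grow with $r$. Bernier and Gr\'ebert \cite{BG21} showed that low actions can be controlled in the energy space when the divisors are bounded below in terms of their smallest index. Their method is used in \cite{BGRi} and \cite{AK}.

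Apart from \cite{AK}, the closest work is that of Bernier, Gr\'ebert and Robert \cite{BGRo}. They combine Strichartz estimates with normal forms for the quintic Schr\"odinger equation on the circle, in $H^\sigma$ with $\sigma>2/5$, and with a convolution potential or a small multiplicative one. The forms of the bound in Theorem \ref{nonres}(ii) and of the time scale in Corollary \ref{times}(ii) are taken from their paper. They point out that their frequency truncation prevents them from treating $L^2$ solutions, and they suggest working directly in space-time. Section \ref{secinv} is an argument of this kind for \eqref{NLS}.

Our almost invariant has the form of those of modulated Fourier expansions \cite{HL,GL}, and it is a loop integral as in Kruskal's theory \cite{Kr}. The difference is that our modulation functions are convolutions in time of the exact solution, indexed by a single integer, so they inherit its Strichartz bounds. For earlier exponential estimates in infinite-dimensional systems close to resonance, see \cite{BGi}.

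On the spectral side, generic simplicity goes back to \cite{Al}. Generic independence of eigenvalues and of squared eigenfunctions is studied in \cite{MS,Ne,PS}. The dual functions of Lemma \ref{dual} are a tool of inverse spectral theory \cite{PT,CKK}, and Lemma \ref{darboux} uses the commutation method of Darboux and Crum \cite{De}.

\subsection{Sketch of the proofs}

Fix a mode $j$. The Picard iterates of order at most $r$ oscillate in time at frequencies $\Omega_k$ with $|k|\le2pr+1$. Sort these frequencies by the value $m$ of $k_j$. The resulting sets are separated modulo $2$ by $\beta_j(4pr+2)$. Hence there are Fourier multipliers in time $\Phi_m$ which select them, and each $\Phi_m$ is an absolutely convergent sum of time translations.

The operator $G_\theta=\sum_me^{\ii m\theta}\Phi_m$ multiplies the frequency $\Omega_k$ by $e^{\ii k_j\theta}$. It therefore commutes with products of iterates. So $G_\theta u$ is a closed loop of approximate solutions, and the symplectic area of this loop, which is proportional to
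\[
\sum_mm\,\|\Phi_mu(t)\|_{L^2}^2,
\]
is almost conserved. To leading order this sum is $I_j(u(t))$. We use only local Strichartz estimates and the conservation laws.

For Theorem \ref{nonres}, the $\Lambda_i$ tend to $0$ modulo $1$. By compactness, $\beta_j(n)>0$ then follows from rational independence. The gradient of $\Omega_k$ with respect to $V$ is $\sum k_i\psi_i^2$. We show that it does not vanish by comparing decay rates at infinity. In dimension one we bound it from below, for every $V$, by testing it against a dual function.

\medskip
\noindent\textbf{Organization of the article.}
Section \ref{secnr} proves Theorem \ref{nonres}. Section \ref{secst} sets up the function spaces and the Picard expansion. Section \ref{secinv} constructs the almost invariants, and Section \ref{secproof} deduces Theorem \ref{main} and Corollary \ref{times}.

\subsection{Notations}
\begin{itemize}
\item $\langle f,g\rangle=\int f\bar g$, $\langle x\rangle=(1+|x|^2)^{1/2}$, and $\|f\|_{\hH^\sigma}^2=\|f\|_{H^\sigma}^2+\|\langle x\rangle^\sigma f\|_{L^2}^2$. The last quantity is equivalent to $\sum|n|^\sigma|\langle f,\varphi_n\rangle|^2$.
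\item $\Pi_M$ is the orthogonal projection onto the span of $\psi_1,\dots,\psi_M$.
\item $k$ always denotes a finitely supported sequence of integers, $\mathbf e_i$ is the $i$-th unit sequence, and $\Theta(k)=\prod_i(2i)^{|k_i|}$. If $k\ne0$ then $\Theta(k)\ge2$, so constants can be absorbed into powers of $\Theta(k)$.
\item The constants $c,C>0$ may change from line to line. In Sections \ref{secst} and \ref{secinv} they depend only on $(d,p,V)$.
\end{itemize}

\section{Non-resonance condition}\label{secnr}

\subsection{Preliminaries on spectral analysis}

The space $\cV$ embeds into the continuous functions vanishing at infinity, and $C_c^\infty$ is dense in it. By the min-max principle, each $\Lambda_j$ is $1$-Lipschitz in $V$ for the $L^\infty$ norm. When $d=1$ all eigenvalues are simple. We use standard analytic perturbation theory \cite[Chapters II and VII]{Ka}. In particular, a simple eigenvalue satisfies, at $t=0$,
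\begin{equation}\label{FH}
\partial_t\Lambda_i(V+tW)=\int W\psi_i^2,\qquad
\partial_t^2\Lambda_i(V+tW)=2\sum_{l\ne i}\frac{\langle W\psi_i,\psi_l\rangle^2}{\Lambda_i-\Lambda_l}.
\end{equation}

Sharper versions of the first lemma are known (see \cite{CKK} for $d=1$). We give a short proof of what we need.

\begin{lem}\label{accum}
For $V\in\cV$, we have $\dist(\Lambda_j,\Z)\to0$. If $d=1$, then $|\Lambda_j-(2j-1)|\le Cj^{-1/8}$, and hence $\inf_j(\Lambda_{j+1}-\Lambda_j)>0$.
\end{lem}

\begin{proof}
Let $\psi=\psi_j$ and $\Lambda=\Lambda_j\ge1$. Then $\|\nabla\psi\|_{L^2}+\|x\psi\|_{L^2}\le C\Lambda^{1/2}$. Put $a=\arctan x_l$, multiply $(T-\Lambda)\psi=-V\psi$ by $2a\partial_l\psi+a'\psi$, and integrate by parts:
\[
2\int a'(\partial_l\psi)^2=\int\big(\tfrac12a'''+2x_la\big)\psi^2-\int V\psi\,(2a\partial_l\psi+a'\psi)\le C\Lambda^{1/2}.
\]
Since $a'\ge\langle x\rangle^{-2}$, summing over $l$ gives $\int\langle x\rangle^{-2}|\nabla\psi|^2\le C\Lambda^{1/2}$. Multiplying the equation by $\langle x\rangle^{-2}\psi$, we then obtain
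\[
\Lambda\int\langle x\rangle^{-2}\psi^2\le\int\langle x\rangle^{-2}|\nabla\psi|^2+C\le C\Lambda^{1/2}.
\]
As $V$ vanishes at infinity, it follows that $\dist(\Lambda_j,\spec T)\le\|V\psi_j\|_{L^2}\to0$. Moreover $\spec T=d+2\N$.

If $d=1$, then $|xV^2|\le\int(V^2+2|xVV'|)$, so $V^2\le C\langle x\rangle^{-1}$. By Cauchy--Schwarz, $\|V\psi_j\|_{L^2}\le Cj^{-1/8}$. This bound is uniform for the potentials $tV$, $0\le t\le1$. For large $j$, continuity in $t$ shows that the odd integer nearest to $\Lambda_j(tV)$ is always $2j-1$.
\end{proof}

\begin{lem}\label{squares}
If $V\in C_c^\infty(\R^d;\R)$ and $\Lambda_1<\dots<\Lambda_m$, then $\psi_1^2,\dots,\psi_m^2$ are linearly independent.
\end{lem}

\begin{proof}
By induction, it suffices to show for $m\ge2$ that $\psi_m^2$ is not a combination of the previous squares. Choose $\nu<\nu'$ with $\Lambda_{m-1}<2\nu+d<2\nu'+d<\Lambda_m$. The function $b_\nu=|x|^\nu e^{-|x|^2/2}$ satisfies
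\[
Tb_\nu=\big(2\nu+d-\nu(\nu+d-2)|x|^{-2}\big)b_\nu .
\]
The eigenfunctions are Schwartz functions. Outside a large ball we have $V=0$, $|x|^2>\Lambda_m$, and $(T-\Lambda_i)b_\nu\ge0$ for $i<m$. The maximum principle gives $|\psi_i|\le Cb_\nu$ there, for $i<m$.

By unique continuation, $\psi_m$ does not vanish identically outside this ball. So there is a real spherical harmonic $Y$, of some degree $l$, such that $f(\varrho)=\int_{\mathbb S^{d-1}}\psi_m(\varrho\omega)Y(\omega)\,d\omega$ is not identically zero there. (For $d=1$, $Y$ is $1$ or $\omega$.) As a radial function, $f$ solves
\[
\big(T+l(l+d-2)|x|^{-2}-\Lambda_m\big)f=0 .
\]
This is an ordinary differential equation, so the zeros of $f$ are isolated. The function $b_{\nu'}$ is a subsolution of the same equation for large $|x|$. Choose a large $\varrho_0$ with $f(\varrho_0)\ne0$. The maximum principle gives $|f|\ge cb_{\nu'}$ for $\varrho\ge\varrho_0$. Thus the spherical means of $\psi_m^2$ are at least $cb_{\nu'}^2$, while those of the other squares are $O(b_\nu^2)=o(b_{\nu'}^2)$.
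\end{proof}

In dimension one, independence can be made quantitative for every potential.

\begin{lem}\label{dual}
Let $d=1$, $V\in\cV$ and $\|V\|_{L^\infty}\le R$. For every $j$ there is a function $\xi$ such that
\[
\|\xi\|_{L^\infty}\le C_Rj^2\qquad\text{and}\qquad-2\int\xi\,(\psi_i^2)'=\delta_{ij}\quad\text{for all }i\ge1.
\]
\end{lem}

\begin{proof}
Let $\psi=\psi_j$ and $Q=x^2+V-\Lambda_j$. Let $\chi$ solve $\chi''=Q\chi$ with
\[
(\chi(0),\chi'(0))=\frac{(-\psi'(0),\psi(0))}{\psi(0)^2+\psi'(0)^2},
\]
so that $\psi\chi'-\psi'\chi=1$. We take $\xi=\psi\chi$. We write the estimates for $x\ge0$; those for $x\le0$ follow by reflection.

Put $a=(\Lambda_j+R+1)^{1/2}$ and $b(x)=a^2+1-x^2$. On $[0,a]$ we have $b\ge1$ and $Q+b=V+R+2$. If $y''=Qy$, the energy $\mathcal E=y'^2+by^2$ therefore satisfies
\[
|\mathcal E'|\le\big((2R+2)b^{-1/2}+|b'|/b\big)\mathcal E .
\]
Since $\int_0^ab^{-1/2}\le\pi/2$ and $\int_0^a|b'|/b=\log b(0)$, we get $y^2\le C_Rb(0)^2(y(0)^2+y'(0)^2)$ on $[0,a]$. Applied to $\psi$ and $\chi$, this gives $|\xi|\le C_Rj^2$ on $[0,a]$.

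For $x\ge a$ we have $Q\ge1$, and
\[
-\psi(x)\psi'(x)=\int_x^\infty(\psi'^2+Q\psi^2)\ge\psi(x)^2 .
\]
The integral is positive. Hence $\psi$ has no zero in $[a,\infty)$, $|\psi|$ decreases there, and $-\psi'/\psi\ge1$. From $\xi'=1+2(\psi'/\psi)\xi$ we deduce $|\xi|\le\max(|\xi(a)|,1/2)$ on $[a,\infty)$. This proves the bound.

Now set $W_1=\psi'\psi_i-\psi\psi_i'$ and $W_2=\chi'\psi_i-\chi\psi_i'$. Then
\begin{equation}\label{wronsk}
\xi'\psi_i^2-\xi(\psi_i^2)'=\chi\psi_iW_1+\psi\psi_iW_2 .
\end{equation}
For $i=j$ the right side is $\psi^2$, whose integral is $1$. For $i\ne j$ it equals $(W_1W_2)'/(\Lambda_i-\Lambda_j)$, because $W_1'=(\Lambda_i-\Lambda_j)\psi\psi_i$ and $W_2'=(\Lambda_i-\Lambda_j)\chi\psi_i$. Since $W_1\to0$ and $|\psi|$ decreases, we have $|W_1/\psi|\le|\Lambda_i-\Lambda_j|\int_x^\infty|\psi_i|\to0$. Therefore
\[
W_1W_2=\frac{W_1}\psi\Big(\psi_i+\xi\,\frac{W_1}\psi\Big)\longrightarrow0\quad\text{at infinity}.
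\]
So the improper integral of \eqref{wronsk} is $\delta_{ij}$. As $\xi\psi_i^2\to0$, an integration by parts concludes the proof.
\end{proof}

\begin{cor}\label{grad}
Let $d=1$, $R>0$ and $P_n\ge(2n)^{-A_0}$. There is $A=A(R,A_0)$ with the following property. For all $V\in\cV$ with $\|V\|_{L^\infty}\le R$ and all $k\ne0$, there is $n\le\Theta(k)^A$ such that
\[
\big|\partial_t\Omega_k(V+tP_n\varphi_n)_{|t=0}\big|\ge\Theta(k)^{-A}.
\]
\end{cor}

\begin{proof}
Let $\Theta=\Theta(k)$ and $f=\sum k_i\psi_i^2$. By \eqref{FH}, the derivative equals $P_n\langle f,\varphi_n\rangle$. The space $\hH^2(\R)$ is an algebra and $\|\psi_i\|_{\hH^2}\le C\|T\psi_i\|_{L^2}\le Ci$. Thus $\|f\|_{\hH^2}\le C\sum|k_i|i^2\le C\Theta^2$. Choose $j$ with $k_j\ne0$. Lemma \ref{dual} gives
\[
1\le Cj^2\|f'\|_{L^1}\le C\Theta^2\|f'\|_{L^2}^{1/2}\|xf'\|_{L^2}^{1/2}\le C\Theta^2\|f\|_{L^2}^{1/4}\|f\|_{\hH^2}^{3/4},
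\]
so $\|f\|_{L^2}\ge c\Theta^{-14}$. On the other hand, $\sum_{n>M}\langle f,\varphi_n\rangle^2\le CM^{-2}\Theta^4$. Hence some $n\le C\Theta^{16}$ satisfies $|\langle f,\varphi_n\rangle|\ge c\Theta^{-22}$. The lower bound on $P_n$ finishes the proof.
\end{proof}

\subsection{Non-resonance for random potentials}

\begin{lem}\label{nonconst}
In any dimension, if $k\ne0$ then $\Omega_k$ is not constant on any non-empty open set $O\subset\cV$.
\end{lem}

\begin{proof}
Fix $i$, and choose $V_0\in O$ at which the multiplicity of $\Lambda_i$ is minimal. Then this eigenvalue does not split under small perturbations. Let $(f_a)$ be a real orthonormal basis of its eigenspace. By first order perturbation theory, the matrix $(\int Wf_af_b)_{a,b}$ is scalar for every $W\in\cV$. If the multiplicity were at least two, we would get $f_1f_2=0$ and $f_1^2=f_2^2$, which is absurd. So $\Lambda_i$ is simple near $V_0$.

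Let $k$ be supported in $\{1,\dots,m\}$. Shrinking $O$ $m$ times, we may assume that $\Lambda_1,\dots,\Lambda_m$ are simple on $O$. At a point of $O\cap C_c^\infty$, the gradient $\sum k_i\psi_i^2$ of $\Omega_k$ is non-zero by Lemma \ref{squares}.
\end{proof}

\begin{prop}\label{indep}
Let $V$ be given by \eqref{random}. Almost surely, $\Omega_k(V)\notin\Z$ for all $k\ne0$.
\end{prop}

\begin{proof}
Fix $k\ne0$ and $y\in\Z$. Since $\cV$ is separable, it is enough to find, around each $V_0\in\cV$, an open ball $\cB$ with $\mathbb P(V\in\cB,\ \Omega_k(V)=y)=0$.

Choose $m$ such that $k$ is supported in $\{1,\dots,m\}$ and $\Lambda_m(V_0)<\Lambda_{m+1}(V_0)$. On a small ball $\cB$, a fixed contour encloses exactly the first $m$ eigenvalues. The power sums $\sum_{i\le m}\Lambda_i^n=\operatorname{tr}\frac1{2\pi\ii}\oint z^n(z-L)^{-1}dz$ are then real analytic on $\cB$. So is the symmetric polynomial
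\[
F=\prod_{\varsigma\in\mathfrak S_m}\Big(\sum_{i\le m}k_i\Lambda_{\varsigma(i)}-y\Big).
\]
By Lemma \ref{nonconst}, the zero set of $F$ is a finite union of closed sets with empty interior. Hence $F(V_*)\ne0$ for some finite combination $V_*\in\cB$ of the $\varphi_n$.

Let $\cV_M=\operatorname{span}\{\varphi_n:|n|\le M\}$, with $M$ so large that $V_*\in\cV_M$. Let $V_{>M}$ be the part of \eqref{random} with $|n|>M$. It tends to $0$ almost surely, so the event
\[
\mathcal A_M=\{V_*+V_{>M}\in\cB,\ F(V_*+V_{>M})\ne0\}
\]
has probability tending to $1$. On $\mathcal A_M$, the function $W\mapsto F(W+V_{>M})$ is analytic and not identically zero on the convex open set $\{W\in\cV_M:W+V_{>M}\in\cB\}$. Its zero set is therefore Lebesgue null. The variable $V-V_{>M}$ has a density on $\cV_M$ and is independent of $V_{>M}$. By Fubini's theorem, $\mathbb P(\mathcal A_M\cap\{V\in\cB,\ F(V)=0\})=0$. Now let $M\to\infty$.
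\end{proof}

\begin{prop}\label{dioph}
Under the assumptions of Theorem \ref{nonres}(ii), almost surely there is $\tau>0$ such that $\dist(\Omega_k,\Z)\ge\Theta(k)^{-\tau}$ for all $k\ne0$.
\end{prop}

\begin{proof}
By Lemma \ref{accum} and the Lipschitz property of the eigenvalues, $\cV$ is covered by countably many balls on each of which all spectral gaps have a common positive lower bound. Fix such a ball $\cB$, and write $\Theta=\Theta(k)$. The sequence $\|P_n\varphi_n\|_{L^\infty}$ is bounded, and $|k|\le\Theta$. By \eqref{FH}, we can choose $A$, independent of $k\neq0$, such that on $\cB$:
\begin{itemize}
\item the conclusion of Corollary \ref{grad} holds;
\item $|\partial_{g_n}^2\Omega_k|\le\Theta^A$ for all $n$;
\item at most $\Theta^A$ integers lie within distance $1$ of $\Omega_k(\cB)$.
\end{itemize}
Here $\partial_{g_n}$ is the derivative in the direction $P_n\varphi_n$.

For $n\ge1$, $y\in\Z$ and $0<\zeta<1$, consider the event
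\[
V\in\cB,\qquad|\Omega_k-y|<\zeta,\qquad|\partial_{g_n}\Omega_k|\ge\Theta^{-A}.
\]
Freeze all the Gaussian variables except $g_n$. The condition $V\in\cB$ confines $g_n$ to an interval. Cut this interval along a grid of mesh $\Theta^{-2A}/2$. On a piece that meets the event, $|\partial_{g_n}\Omega_k|\ge\Theta^{-A}/2$ throughout, so the event occupies a length at most $4\zeta\Theta^A$ of it. The suprema of the Gaussian density over the pieces add up to at most $C\Theta^{2A}$. Thus the event has probability at most $C\zeta\Theta^{3A}$.

Summing over $n\le\Theta^A$ and over $y$ gives
\[
\mathbb P\big(V\in\cB,\ \dist(\Omega_k,\Z)<\zeta\big)\le C\zeta\,\Theta^{5A}.
\]
Take $\zeta=\gamma\Theta^{-5A-2}$ with $0<\gamma<1$, and sum over $k$. Since
\[
\sum_k\Theta(k)^{-2}=\prod_{i\ge1}\Big(1+2\sum_{l\ge1}(2i)^{-2l}\Big)<\infty,
\]
the total probability is $O(\gamma)$. So almost every $V\in\cB$ satisfies $\dist(\Omega_k,\Z)\ge\gamma\Theta^{-5A-2}$ for some $\gamma>0$ and all $k\ne0$. Finally, absorb $\gamma$ into the exponent.
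\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{nonres}}]
(i) By Lemma \ref{accum}, the set $\{0\}\cup\{\pm\Lambda_i:i\ne j\}$ is compact in $\R/\Z$. So is the set of sums of $n$ of its elements. By Proposition \ref{indep}, almost surely this set contains none of the finitely many points $m\Lambda_j$, $0<|m|\le n$. Its distance to them is positive, and is a lower bound for $\beta_j(n)$.

(ii) We use the induction of \cite{BG21,BGRo}. Let $\tau$ be given by Proposition \ref{dioph}, and let $C_V$ be such that $\dist(\Lambda_i,\Z)\le C_Vi^{-1/8}$. If $|k|\le n$ and $k_j\ne0$, write
\[
k=k_j\mathbf e_j\pm\mathbf e_{i_1}\pm\dots\pm\mathbf e_{i_b},\qquad b=|k|-|k_j|,\quad i_1\le\dots\le i_b,\quad i_a\ne j .
\]
For $0\le a\le b$, let $k^{(a)}\ne0$ be the sum of the first $a+1$ terms, and put $M_a=(2j)^n(2i_1)\cdots(2i_a)$. Then $M_a\ge\Theta(k^{(a)})$ and $M_a\ge2n$. Let $a$ be the first index such that either $a=b$ or $2nC_Vi_{a+1}^{-1/8}\le M_a^{-\tau}$. The terms of $k-k^{(a)}$ contribute at most $M_a^{-\tau}/2$ modulo $\Z$, so
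\[
\dist(\Omega_k,\Z)\ge\tfrac12M_a^{-\tau}.
\]
For $a'<a$ we have $i_{a'+1}<(2nC_VM_{a'}^\tau)^8$. Hence $M_{a'+1}\le M_{a'}^{A'}$, where $A'>1$ depends only on $\tau$ and $C_V$. It follows that $M_a\le(2j)^{n(A')^n}$, which gives (ii) for $A$ large enough.

(iii) Almost every $E\in\R^N$ satisfies $\dist(k'\cdot E,\Z)\ge\gamma|k'|^{-N-1}$ for some $\gamma>0$ and all $k'\in\Z^N\setminus\{0\}$. Take the potential of Lemma \ref{darboux}. Its first eigenvalues are $E_1,\dots,E_N$, and all the others are integers.
\end{proof}

\section{Space-time formalism}\label{secst}

\subsection{Functional setting}

Put $\delta=\|u^{(0)}\|_{L^2}$, $\eta=\eps^{2p}$ and $v=u/\delta$. The equation becomes
\begin{equation}\label{eqv}
\ii\partial_tv=Lv+\cN(v),\qquad\|v(0)\|_{L^2}=1,
\end{equation}
where $\cN(v)=\cN(v,\dots,v)$ and $\cN(f_1,\dots,f_{2p+1})=\pm\delta^{2p}f_1\bar f_2f_3\cdots\bar f_{2p}f_{2p+1}$.

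If $s=0$, let $\lambda=1$ and $\mathcal D=\{\mathrm{Id}\}$. If $s>0$, let
\[
\lambda=\|v(0)\|_{\hH^1}\ge1,\qquad\mathcal D=\{\mathrm{Id}\}\cup\{\lambda^{-1}x_l,\ \lambda^{-1}\partial_l:1\le l\le d\}.
\]
Let $X$ be $L^2$ or $\hH^1$, respectively, with the norm $\|f\|_X=\sum_{D\in\mathcal D}\|Df\|_{L^2}$. In both cases $\delta\lambda^s=\eps$ and $\|v(0)\|_X\le C$. Define
\[
q=(2p+1)\max\Big(1,\frac2{dp}\Big),\qquad\frac1\rho=\frac12-\frac2{dq},\qquad\rho_*=dpq .
\]
A direct computation gives
\begin{equation}\label{expo}
\frac2q+\frac d\rho=\frac d2,\qquad\frac1\rho+\frac{2p}{\rho_*}=\frac12,\qquad\frac1\rho-\frac1{\rho_*}=\frac sd .
\end{equation}
For a compact interval $\cI$, let $S(\cI)$ be the space of $f\in C(\cI;X)$ with finite norm
\[
\|f\|_{S(\cI)}=\sum_{D\in\mathcal D}\big(\|Df\|_{L^\infty(\cI;L^2)}+\|Df\|_{L^q(\cI;L^\rho)}\big).
\]
For $\ell\in\Z$ we write $\cI_\ell=[\ell\pi,(\ell+1)\pi]$, $\|f\|_\ell=\|f\|_{S(\cI_\ell)}$ and $|F|_\ell=\|F\|_{L^1(\cI_\ell;X)}$. The Duhamel operator is $\Gamma F(t)=-\ii\int_0^te^{-\ii(t-t')L}F(t')\,dt'$.

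\begin{lem}\label{strich}
If $|\cI|\le\pi$ and $\ell\in\Z$, then
\begin{gather}
\|e^{-\ii tL}f\|_{S(\cI)}\le C\|f\|_X,\qquad
\|\Gamma F\|_\ell\le C\langle\ell\rangle\max_{|\ell'|\le|\ell|}|F|_{\ell'},\label{lin}\\
\|\cN(f_1,\dots,f_{2p+1})\|_{L^1(\cI;X)}\le C\eta\prod_i\|f_i\|_{S(\cI)}.\label{multi}
\end{gather}
Moreover, $\|\Pi_Mf\|_X\le C\|f\|_X$ and $\Pi_Mf\to f$ in $X$.
\end{lem}

\begin{proof}
With $R=\|V\|_{L^\infty}$, the norm $\langle(L+R)f,f\rangle^{1/2}$ is equivalent to that of $\hH^1$. Hence $e^{-\ii tL}$ and $\Pi_M$ are uniformly bounded on $L^2$ and on $\hH^1$, and $\Pi_M\to\mathrm{Id}$ strongly on both. Multiplication by $V$ is also bounded on both spaces: use $H^1\subset L^\infty$ if $d=1$, and $H^1\subset L^4$ if $2\le d\le4$. All these operators are therefore bounded on $X$, uniformly in $\lambda$.

Mehler's formula gives $\|e^{-\ii tT}\|_{L^1\to L^\infty}\le C|t|^{-d/2}$ for $0<|t|\le\pi/4$. Since $q>2$ and $2/q+d/\rho=d/2$, the Strichartz estimate $\|e^{-\ii tT}f\|_{L^q(\cI;L^\rho)}\le C\|f\|_{L^2}$ follows \cite{KT}. The operators $x_le^{-\ii tT}$ and $\partial_le^{-\ii tT}$ are combinations of $e^{-\ii tT}x_l$ and $e^{-\ii tT}\partial_l$ with bounded coefficients. Thus $\|e^{-\ii tT}f\|_{S(\cI)}\le C\|f\|_X$. Now $g=e^{-\ii tL}f$ solves $\ii\partial_tg=Tg+Vg$, and $\|g(t)\|_X+\|Vg(t)\|_X\le C\|f\|_X$. Duhamel's formula on $\cI$ and Minkowski's inequality give the first bound in \eqref{lin}. Another use of Minkowski's inequality gives the second.

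By \eqref{expo} and the Gagliardo--Nirenberg inequality, $\|f\|_{L^{\rho_*}}\le C\lambda^s\sum_D\|Df\|_{L^\rho}$. The Leibniz rule and H\"older's inequality, with one factor in $L^\rho$ and the others in $L^{\rho_*}$, yield
\[
\|\cN(f_1,\dots,f_{2p+1})\|_X\le C(\delta\lambda^s)^{2p}\prod_i\sum_D\|Df_i\|_{L^\rho}.
\]
Since $q\ge2p+1$, H\"older's inequality in time gives \eqref{multi}.
\end{proof}

\begin{prop}[Global well-posedness]\label{gwp}
There is $\eps_*=\eps_*(d,p,V)\in(0,1)$ such that, for $\eps\le\eps_*$, equation \eqref{eqv} has a unique solution belonging to $S(\cI)$ for all compact $\cI$. It satisfies $\|v(t)\|_{L^2}=1$, and $\|v\|_{S(\cI)}\le C$ whenever $|\cI|\le\pi$.
\end{prop}

\begin{proof}
Given $C'$, Lemma \ref{strich} and the contraction principle solve the equation on an interval of length $\pi$ for all data with $X$ norm at most $C'$, provided $\eta$ is small in terms of $C'$. The $S$ norm of the solution is at most $CC'$. Uniqueness holds because \eqref{multi} uses only the $L^q$ norms in time, which are small on short intervals. It remains to bound $\|v(t)\|_X$ a priori.

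Since $\cN(v)\in L^1_{\rm loc}(L^2)$, we have $\partial_t\|v\|_{L^2}^2=2\operatorname{Im}\langle\cN(v),v\rangle=0$. This settles the case $s=0$. For $s>0$, let $H(v)=\langle Lv,v\rangle\pm\frac{\delta^{2p}}{p+1}\|v\|_{L^{2p+2}}^{2p+2}$. Then
\[
\partial_tH(\Pi_Mv)=2\operatorname{Re}\langle\cN(\Pi_Mv)-\cN(v),\partial_t\Pi_Mv\rangle .
\]
By Duhamel's formula and Lemma \ref{strich}, $\Pi_Mv\to v$ in $S(\cI)$, so the first factor tends to $0$ in $L^1(\cI;\hH^1)$. The second is bounded in the dual of $\hH^1$, because $\hH^1\subset L^{2p+2}$. Hence $H$ is conserved.

The Gagliardo--Nirenberg inequality gives $\|v\|_{L^{2p+2}}^{2p+2}\le C\|v\|_{\hH^1}^{2+2ps}$. So $y(t)=\|v(t)\|_{\hH^1}/\lambda$ satisfies $y(0)=1$ and $y^2\le C+C\eta y^{2+2ps}$. For small $\eta$, continuity gives $y\le C$, that is, $\|v(t)\|_X\le C$.
\end{proof}

\subsection{Class of Picard iterates}

From now on $\eps\le\eps_*$. Define, for all $t\in\R$,
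\begin{equation}\label{picard}
w_0=e^{-\ii tL}v(0),\qquad w_{n+1}=\Gamma F_n,\qquad
F_n=\sum_{a_1+\dots+a_{2p+1}=n}\cN(w_{a_1},\dots,w_{a_{2p+1}}).
\end{equation}

\begin{lem}\label{telescope}
Let $|\cI|\le\pi$, $n\ge0$ and $A,\kappa>0$. Suppose that $\|f_a\|_{S(\cI)}\le A\kappa^a$ for $0\le a<n$, and that $\|f-\sum_{b<a}f_b\|_{S(\cI)}\le A\kappa^a$ for $0\le a\le n$. Then
\[
\Big\|\cN(f)-\sum_{a_1+\dots+a_{2p+1}<n}\cN(f_{a_1},\dots,f_{a_{2p+1}})\Big\|_{L^1(\cI;X)}\le C(n+1)^{2p}\eta A^{2p+1}\kappa^n .
\]
\end{lem}

\begin{proof}
For $n=0$ this is \eqref{multi}. For $n\ge1$, expand the arguments one at a time. The difference equals
\[
\sum_{i=1}^{2p+1}\ \sum_{a_1+\dots+a_{i-1}<n}
\cN\Big(f_{a_1},\dots,f_{a_{i-1}},\ f-\!\!\sum_{b<n-a_1-\dots-a_{i-1}}\!\!f_b,\ f,\dots,f\Big).
\]
There are at most $(2p+1)n^{2p}$ terms, and \eqref{multi} bounds each by $C\eta A^{2p+1}\kappa^n$.
\end{proof}

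\begin{prop}\label{expansion}
There are $C_0,C_1\ge1$ such that, for $r\ge1$ and $\kappa_r:=C_1r^{2p}\eta$,
\[
\|w_n\|_\ell\le C_0(\kappa_r\langle\ell\rangle)^n,\qquad
\Big\|v-\sum_{a<n}w_a\Big\|_\ell\le C_0(\kappa_r\langle\ell\rangle)^n
\qquad(0\le n\le r,\ \ell\in\Z).
\]
\end{prop}

\begin{proof}
The case $n=0$ follows from \eqref{lin} and Proposition \ref{gwp}, and fixes $C_0$. Suppose the bounds hold up to some $n<r$. We have
\[
w_{n+1}=\Gamma F_n,\qquad v-\sum_{a\le n}w_a=\Gamma\Big(\cN(v)-\sum_{a<n}F_a\Big).
\]
The sum defining $F_n$ has at most $r^{2p}$ terms. By \eqref{multi} and Lemma \ref{telescope}, both source terms have $|\cdot|_\ell$ norm at most $Cr^{2p}\eta C_0^{2p+1}(\kappa_r\langle\ell\rangle)^n$. By \eqref{lin}, applying $\Gamma$ costs a factor $C\langle\ell\rangle$. The induction closes if $C_1\ge CC_0^{2p}$.
\end{proof}

These bounds hold for all $\ell$, including those for which the Picard series may diverge. We next describe the time frequencies of the iterates. Let
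\[
\cK_n=\Big\{k:\ \sum_ik_i=1,\ |k|\le2pn+1\Big\}.
\]
These sets increase with $n$, they contain every $\mathbf e_i$, and
\begin{equation}\label{sumset}
\cK_{a_1}-\cK_{a_2}+\dots+\cK_{a_{2p+1}}\subset\cK_{a_1+\dots+a_{2p+1}+1}.
\end{equation}

\begin{defi}[Class $\mathscr E_n$]
A \emph{monomial of order $n$} is a function $t^be^{-\ii t\Omega_k}\psi_i(x)$ with $b\in\N$, $k\in\cK_n$ and $i\ge1$. We write $f\in\mathscr E_n$ if there are finite linear combinations $f^M$ of such monomials such that
\[
\|f^M-f\|_\ell\to0\ \text{ for every }\ell,\qquad\sup_{M,\ell}\,\langle\ell\rangle^{-n}\|f^M\|_\ell<\infty .
\]
\end{defi}

\begin{lem}\label{class}
For every $n\ge0$, $w_n\in\mathscr E_n$.
\end{lem}

\begin{proof}
Define $w_n^M$ by \eqref{picard}, with $\Pi_Mv(0)$ in place of $v(0)$ and $\Gamma\Pi_M$ in place of $\Gamma$. By dominated convergence, $\Pi_M\to\mathrm{Id}$ strongly on $L^1(\cI_\ell;X)$. The convergence $w_n^M\to w_n$ and the uniform bound then follow from Lemma \ref{strich}, by induction on $n$.

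The function $w_0^M$ is a combination of monomials of order $0$. Moreover,
\[
\Gamma\big(t^be^{-\ii t\Omega_k}\psi_i\big)=\big(Q(t)e^{-\ii t\Omega_k}+z\,e^{-\ii t\Lambda_i}\big)\psi_i
\]
for a polynomial $Q$ and a constant $z$, whether or not $\Omega_k=\Lambda_i$. Together with \eqref{sumset}, this shows by induction that $w_n^M$ is a finite combination of monomials of order $n$.
\end{proof}

The truncation will be used only to prove exact identities. We need no rate of convergence in $M$, and this is why the argument works in $L^2$.

\section{Almost invariant theorem}\label{secinv}

The following theorem takes the place of a Birkhoff normal form.

\begin{thm}\label{invariant}
There is $C_2=C_2(d,p,V)\ge1$ with the following property. Let $j\ge1$ and $r\ge2$ satisfy $\beta_j(4pr+2)>0$, and put
\[
K=\frac{C_2\,r^{2p+3}}{\beta_j(4pr+2)} .
\]
If $\eps\le\eps_*$ and $K^3\eta\le1$, there is a function $J:\R\to\R$ such that, for all $t\in\R$,
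\begin{align}
|J(t)-J(0)|&\le C(1+|t|)\,\eta\,K^{2p+2}(K\eta)^r,\label{drift}\\
|J(t)-I_j(v(t))|&\le C\,\beta_j(4p+2)^{-2}\,\eta .\label{close}
\end{align}
\end{thm}

\begin{proof}
$\bullet$ \textbf{Step 1: the filters.} This step also applies to $r=1$. Let $\beta=\beta_j(4pr+2)$ and
\[
\Sigma_m=\{\Omega_k:k\in\cK_r,\ k_j=m\}+2\Z,\qquad m\in\Z .
\]
This set is empty for $|m|>2pr+1$. Definition \ref{defbeta}, applied to differences of elements of $\cK_r$, gives $\dist(\Sigma_m,\Sigma_{m'})\ge\beta$ for $m\ne m'$.

Let $h=\beta/(4r+4)$. Take a smooth $\zeta\ge0$ supported in $[-h,h]$, with $\int\zeta=1$ and $\|\zeta'\|_{L^1}\le C/h$. Let $\phi_m$ be the indicator function of $\Sigma_m+(-\beta/2,\beta/2)$, convolved $r+1$ times with $\zeta$. Then $\phi_m$ is smooth and $2$-periodic. It equals $1$ near $\Sigma_m$, and $0$ near $\Sigma_{m'}$ for $m'\ne m$. Putting one derivative on each of $n$ factors gives $\|\phi_m^{(n)}\|_{L^\infty}\le(C/h)^n$ for $n\le r+1$.

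Write $\phi_m(\tau)=\sum_\ell c_{m,\ell}e^{-\ii\pi\ell\tau}$. By Cauchy--Schwarz and Parseval, $\sum_\ell\langle\ell\rangle^n|c_{m,\ell}|\le(Cr/\beta)^{n+1}$ for $n\le r$. Summing over $|m|\le2pr+1$, we find
\begin{equation}\label{moments}
\sum_{m,\ell}(1+|m|)\langle\ell\rangle^n|c_{m,\ell}|\le B^{n+1}\quad(0\le n\le r),\qquad B=B_r:=\frac{C_3r^3}\beta,
\end{equation}
with $C_3=C_3(p)\ge1$. We set $C_2=C_1C_3$, so that $K=C_1r^{2p}B$ and $B\kappa_r=K\eta$.

For functions of polynomial growth in time, define
\[
\Phi_mf(t)=\sum_\ell c_{m,\ell}\,f(t+\ell\pi),\qquad G_\theta=\sum_me^{\ii m\theta}\Phi_m .
\]
By \eqref{moments}, for $n\le r$,
\begin{equation}\label{filterbound}
\|f\|_\ell\le A\langle\ell\rangle^n\ \text{ for all }\ell\quad\Longrightarrow\quad\sum_m(1+|m|)\|\Phi_mf\|_0\le AB^{n+1}.
\end{equation}
The same implication holds for the norms $|\cdot|_\ell$.

\medskip
\noindent$\bullet$ \textbf{Step 2: the filters commute with products of iterates.}
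We have $\Phi_m(e^{-\ii t\tau})=\phi_m(\tau)e^{-\ii t\tau}$. Differentiate this $b$ times in $\tau$ at a point $\Omega_k$ with $k\in\cK_r$, near which $\phi_m$ is constant. We get
\begin{equation}\label{select}
\Phi_m(t^be^{-\ii t\Omega_k})=\mathbf 1_{k_j=m}\,t^be^{-\ii t\Omega_k},\qquad
G_\theta(t^be^{-\ii t\Omega_k})=e^{\ii k_j\theta}\,t^be^{-\ii t\Omega_k}.
\end{equation}
We claim that, if $f_i\in\mathscr E_{a_i}$ and $a_1+\dots+a_{2p+1}<r$, then
\begin{equation}\label{morphism}
G_\theta\,\cN(f_1,\dots,f_{2p+1})=\cN(G_\theta f_1,\dots,G_\theta f_{2p+1}).
\end{equation}
Suppose first that the $f_i$ are monomials, with indices $k^{(i)}$. The time frequency of their product is $\Omega_k$, where $k=k^{(1)}-k^{(2)}+\dots+k^{(2p+1)}$ belongs to $\cK_r$ by \eqref{sumset}. By \eqref{select}, both sides equal $e^{\ii k_j\theta}\cN(f_1,\dots,f_{2p+1})$. The identity extends to finite combinations. It then extends to the classes $\mathscr E_{a_i}$ by \eqref{multi} and dominated convergence, since the $c_{m,\ell}$ decay faster than any power of $\ell$.

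\medskip
\noindent$\bullet$ \textbf{Step 3: a loop of approximate solutions.}
Let $E_\theta=G_\theta\cN(v)-\cN(G_\theta v)$. By Lemma \ref{class} and \eqref{morphism},
\[
E_\theta=G_\theta\Big(\cN(v)-\sum_{n<r}F_n\Big)
-\Big(\cN(G_\theta v)-\sum_{a_1+\dots+a_{2p+1}<r}\cN(G_\theta w_{a_1},\dots,G_\theta w_{a_{2p+1}})\Big).
\]
Proposition \ref{expansion} and Lemma \ref{telescope} give $|\cN(v)-\sum_{n<r}F_n|_\ell\le Cr^{2p}\eta(\kappa_r\langle\ell\rangle)^r$. By \eqref{filterbound}, the first term has $|\cdot|_0$ norm at most $Cr^{2p}\eta B(K\eta)^r$.

For the second term, Proposition \ref{expansion} and \eqref{filterbound} give, for $0\le n\le r$,
\[
\|G_\theta w_n\|_0\le C_0B(K\eta)^n,\qquad\Big\|G_\theta v-\sum_{a<n}G_\theta w_a\Big\|_0\le C_0B(K\eta)^n .
\]
So Lemma \ref{telescope} applies on $\cI_0$, with $A=C_0B$ and $\kappa=K\eta$. Altogether,
\begin{equation}\label{defect}
|E_\theta|_0\le Cr^{2p}\eta\,B^{2p+1}(K\eta)^r\qquad\text{for all }\theta .
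\end{equation}

\medskip
\noindent$\bullet$ \textbf{Step 4: the almost invariant.} Define
\[
J(t)=\sum_mm\,\|\Phi_mv(t)\|_{L^2}^2 .
\]
The series defining $\Phi_mv$ and $\Phi_m\cN(v)$ converge absolutely in $S(\cI)$ and in $L^1(\cI;X)$. Hence $\ii\partial_t\Phi_mv=L\Phi_mv+\Phi_m\cN(v)$ in the Duhamel sense. In particular, $e^{\ii tL}\Phi_mv$ is locally absolutely continuous in $L^2$. For almost every $t$, Parseval's identity in $\theta$ gives
\[
J'=2\sum_mm\operatorname{Im}\langle\Phi_m\cN(v),\Phi_mv\rangle
=\frac1\pi\int_0^{2\pi}\operatorname{Re}\langle G_\theta\cN(v),\partial_\theta G_\theta v\rangle\,d\theta .
\]
We now use the Hamiltonian structure. For almost every $t$, the function $\theta\mapsto\int|G_\theta v|^{2p+2}dx$ is a trigonometric polynomial, whose coefficients are finite by \eqref{multi}. Therefore
\[
\int_0^{2\pi}\operatorname{Re}\langle\cN(G_\theta v),\partial_\theta G_\theta v\rangle\,d\theta
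=\pm\frac{\delta^{2p}}{2p+2}\int_0^{2\pi}\partial_\theta\Big(\int|G_\theta v|^{2p+2}dx\Big)d\theta=0 .
\]
It follows that $J'=\frac1\pi\int_0^{2\pi}\operatorname{Re}\langle E_\theta,\partial_\theta G_\theta v\rangle\,d\theta$. By \eqref{filterbound}, $\|\partial_\theta G_\theta v\|_0\le C_0B$. With \eqref{defect} and $r^{2p}B\le K$, this yields
\begin{equation}\label{onestep}
\int_0^\pi|J'(t)|\,dt\le C\eta\,K^{2p+2}(K\eta)^r .
\end{equation}

So far we have used only equation \eqref{eqv} and the bounds of Proposition \ref{gwp}. Every translate $v(\cdot+t_0)$ satisfies them, with the same $\delta$, $\lambda$ and constants. The filters commute with translations, so the function associated with $v(\cdot+t_0)$ is $J(\cdot+t_0)$. Thus \eqref{onestep} holds on every interval of length $\pi$, and \eqref{drift} follows.

\medskip
\noindent$\bullet$ \textbf{Step 5: comparison with the action.}
By the same translation argument, it suffices to prove \eqref{close} at $t=0$. By \eqref{select} and approximation,
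\[
\Phi_1w_0(0)=\langle v(0),\psi_j\rangle\psi_j,\qquad\Phi_mw_0=0\quad\text{for }m\notin\{0,1\}.
\]
Hence $|J(0)-I_j(v(0))|\le2Z+Z^2$, where $Z=\sum_m|m|\,\|\Phi_m(v-w_0)\|_0$.

Let $\Phi_m^{(1)}$ be the filters of Step 1 for $r=1$. By \eqref{select}, $\Phi_m^{(1)}$ and $\Phi_m$ agree on monomials of order $1$, and hence on $\mathscr E_1$. Thus
\[
\Phi_m(v-w_0)=\Phi_m^{(1)}w_1+\Phi_m(v-w_0-w_1).
\]
Apply Proposition \ref{expansion} and \eqref{filterbound}, with $r=1$ for the first term. We obtain
\[
Z\le C_0\kappa_1B_1^2+C_0\kappa_r^2B^3\le CB_1^2\eta+CK^3\eta^2\le CB_1^2\eta .
\]
Since $B_1\le K$, we also have $Z\le C$. As $B_1=C_3/\beta_j(4p+2)$, this proves \eqref{close}.
\end{proof}

\section{Proof of the main result}\label{secproof}

\begin{proof}[\textbf{Proof of Theorem \ref{main}}]
Take $c=\min(\eps_*,C_2^{-p-2})$. Then \eqref{small} gives $\eps\le\eps_*$ and $K^{p+2}\eps\le1$. In particular $K^3\eta\le1$, so Theorem \ref{invariant} applies. Since $r\ge2$,
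\[
K^{2p+2}(K\eta)^r\le\big(K^{p+2}\eps^{2p}\big)^r\le\eps^{(2p-1)r}\le\eps^r .
\]
For $|t|\le\eps^{-r}$, estimate \eqref{drift} therefore gives $|J(t)-J(0)|\le C\eta$. Using \eqref{close} at times $0$ and $t$, we get
\[
|I_j(v(t))-I_j(v(0))|\le C\beta_j(4p+2)^{-2}\eps^{2p}.
\]
It remains to multiply by $\delta^2=\|u^{(0)}\|_{L^2}^2$.
\end{proof}

\begin{proof}[\textbf{Proof of Corollary \ref{times}}]
Part (i) is immediate from Theorems \ref{main} and \ref{nonres}(i).

(ii) By Theorem \ref{nonres}(ii), there is $A_1>1$ such that the right side of \eqref{small} is at least $(2j)^{-A_1^r}$ for all $j\ge1$ and $r\ge2$. Let $\eps\le\eps_*$, and put
\[
y=\frac1{\log A_1}\log\frac{\log(1/\eps)}{\log(2j)},\qquad\mu=\frac1{2\log A_1}.
\]
Then $\eps=(2j)^{-A_1^y}$, and the time scale in the statement is $\eps^{-y/2}$. If $y\ge2$, Theorem \ref{main} applies with $r=\lfloor y\rfloor\ge y/2$, and gives $\Delta_j(t)\le C(2j)^{2A^{4p+2}}\eps^{2p}$. If $y<2$, conservation of mass gives $\Delta_j(t)\le1\le(2j)^{2pA_1^2}\eps^{2p}$ for all $t$. Both bounds have the required form.

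(iii) By Theorem \ref{nonres}(iii), for $j\le N$ the right side of \eqref{small} is at least $c'r^{-1/a}$, with $c'>0$. Take $r=\lfloor(c'/\eps)^a\rfloor$. For small $\eps$ we have $r\ge2$ and $\eps^{-r}=\exp(r\log(1/\eps))\ge\exp(\eps^{-a})$.
\end{proof}

\appendix
\section{Appendix}

We construct the potentials used in Theorem \ref{nonres}(iii). The full inverse spectral problem is treated in \cite{CKK}.

\begin{lem}\label{darboux}
Let $d=1$ and $E_1<\dots<E_N<2N+1$. There is a smooth $V\in\cV$ such that $\Lambda_j=E_j$ for $j\le N$ and $\Lambda_j=2j-1$ for $j>N$.
\end{lem}

\begin{proof}
Let $\mathcal W\subset\cV$ be the set of smooth, even, real $V$ with $V=O(x^{-2})$ and $V'=O(|x|^{-1})$ at infinity. We show that, for $V\in\mathcal W$ and $E<\Lambda_1(V)$, there is $\widetilde V\in\mathcal W$ with
\[
\spec(T+\widetilde V)=\big(\{E\}\cup\spec(T+V)\big)+2 .
\]
The lemma follows by applying this $N$ times, starting from $V=0$, with $E=E_{N-i}-2(N-i)$ at step $i=0,\dots,N-1$.

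Let $y$ be the even solution of $(T+V-E)y=0$ with $y(0)=1$. It is positive: if $y(\pm x_0)=0$, then $y\mathbf 1_{[-x_0,x_0]}$ would have Rayleigh quotient $E<\Lambda_1$. For large $x$ we have $y''\ge y$. If $y'$ stayed negative there, $y$ would be bounded and integrable, hence an eigenfunction, which is impossible. So $m=y'/y$ is non-negative for large $x$.

The odd function $f=m-x$ satisfies
\[
f'+(m+x)f=V-E-1,\qquad f''+2mf'=V'-2f .
\]
By variation of constants, if $g'+ag=O(x^{-n})$ and $a(x)\ge x$ for large $x$, then $g=O(x^{-n-1})$. The first equation thus gives $f=O(x^{-1})$. The second gives $f'=O(x^{-2})$, and then $f''=O(x^{-1})$. Hence $\widetilde V:=V-2f'$ belongs to $\mathcal W$.

The operator $\mathsf A=\partial_x-m$ is closed on $\hH^1$, and
\[
\mathsf A^*\mathsf A=T+V-E,\qquad\mathsf A\mathsf A^*=T+\widetilde V-E-2 .
\]
These two operators have the same non-zero spectrum \cite{De}. The kernel of $\mathsf A^*$ is spanned by $1/y\in\hH^1$, so $0$ is an eigenvalue of the second one. This proves the claim.
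\end{proof}

\begin{thebibliography}{99}\small
\bibitem{AK} C. Abou Khalil, \emph{Birkhoff normal form in low regularity for the nonlinear quantum harmonic oscillator}, arXiv:2211.13076.
\bibitem{Al} J. H. Albert, \emph{Genericity of simple eigenvalues for elliptic PDE's}, Proc. Amer. Math. Soc. 48 (1975).
\bibitem{BGi} D. Bambusi, A. Giorgilli, \emph{Exponential stability of states close to resonance in infinite-dimensional Hamiltonian systems}, J. Stat. Phys. 71 (1993).
\bibitem{BG06} D. Bambusi, B. Gr\'ebert, \emph{Birkhoff normal form for partial differential equations with tame modulus}, Duke Math. J. 135 (2006).
\bibitem{BG21} J. Bernier, B. Gr\'ebert, \emph{Birkhoff normal forms for Hamiltonian PDEs in their energy space}, arXiv:2102.09852.
\bibitem{BGRi} J. Bernier, B. Gr\'ebert, G. Rivi\`ere, \emph{Dynamics of nonlinear Klein--Gordon equations in low regularity on $\mathbb S^2$}, arXiv:2109.02267.
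\bibitem{BGRo} J. Bernier, B. Gr\'ebert, T. Robert, \emph{Dynamics of quintic nonlinear Schr\"odinger equations in $H^{2/5^+}(\mathbb T)$}, arXiv:2305.05236.
\bibitem{CKK} D. Chelkak, P. Kargaev, E. Korotyaev, \emph{Inverse problem for harmonic oscillator perturbed by potential, characterization}, Comm. Math. Phys. 249 (2004).
\bibitem{De} P. Deift, \emph{Applications of a commutation formula}, Duke Math. J. 45 (1978).
\bibitem{GL} L. Gauckler, C. Lubich, \emph{Nonlinear Schr\"odinger equations and their spectral semi-discretizations over long times}, Found. Comput. Math. 10 (2010).
\bibitem{GIP} B. Gr\'ebert, R. Imekraz, \'E. Paturel, \emph{Normal forms for semilinear quantum harmonic oscillators}, Comm. Math. Phys. 291 (2009).
\bibitem{HL} E. Hairer, C. Lubich, \emph{Long-time energy conservation of numerical methods for oscillatory differential equations}, SIAM J. Numer. Anal. 38 (2000).
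\bibitem{Ka} T. Kato, \emph{Perturbation Theory for Linear Operators}, Springer, 1966.
\bibitem{KT} M. Keel, T. Tao, \emph{Endpoint Strichartz estimates}, Amer. J. Math. 120 (1998).
\bibitem{Kr} M. Kruskal, \emph{Asymptotic theory of Hamiltonian and other systems with all solutions nearly periodic}, J. Math. Phys. 3 (1962).
\bibitem{MS} P. Mason, M. Sigalotti, \emph{Generic controllability properties for the bilinear Schr\"odinger equation}, Comm. Partial Differential Equations 35 (2010).
\bibitem{Ne} V. Nersesyan, \emph{Global approximate controllability for Schr\"odinger equation in higher Sobolev norms and applications}, arXiv:0905.2438.
\bibitem{PT} J. P\"oschel, E. Trubowitz, \emph{Inverse Spectral Theory}, Academic Press, 1987.
\bibitem{PS} Y. Privat, M. Sigalotti, \emph{The squares of the Laplacian-Dirichlet eigenfunctions are generically linearly independent}, arXiv:0809.2889.
\end{thebibliography}

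\end{document}
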